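\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}\newcommand{\Pp}{\mathbb P}\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}\newcommand{\cH}{\mathcal H}\newcommand{\cO}{\mathcal O}
\newcommand{\m}{\mathfrak m}\newcommand{\ft}{\mathfrak t}\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}\newcommand{\sH}{\mathsf H}
\DeclareMathOperator{\rk}{rank}\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{On the number of symmetric sign matrices with repeated eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

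\begin{abstract}
Vu conjectured that a random symmetric $n\times n$ sign matrix has a repeated eigenvalue with probability $4^{-n+o(n)}$. The known upper bound was $e^{-cn}$ with a small unspecified $c$. We prove the bound $2^{-n+o(n)}$, and we prove the conjectured rate for all eigenvalues of algebraic degree $o(\sqrt{n/\log n})$. For the random graph $G(n,p)$ with $p\le 0.24$ we find the exact rate, $(1-p)^{2n+o(n)}$, with no restriction on the eigenvalue. The proofs rest on one structure theorem: apart from very rare matrices, every eigenvalue determines some row, given the other rows, up to $2^{o(n)}$ choices.
\end{abstract}
\maketitle

\section{Introduction}
The real symmetric $n\times n$ matrices with a repeated eigenvalue form an algebraic set $\Delta$ of codimension two. Breiding, Kozhasov and Lerario \cite{BKL} found the volume of $\Delta$ on the unit sphere and used it to bound the probability that a Gaussian matrix comes close to $\Delta$. A matrix with discrete entries can land on $\Delta$ exactly. Here we ask how often this happens, both for $\Delta$ and for its strata of higher multiplicity.

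We treat two models together. In the \emph{sign model} the entries of the symmetric matrix $A_n$ on and above the diagonal are independent and uniform on $S=\{-1,1\}$, and we put $p=\frac12$. In the \emph{graph model} $A_n$ is the adjacency matrix of $G(n,p)$ for a fixed $0<p\le\frac12$, and $S=\{0,1\}$. We write
$$q=1-p,\qquad \sH=-p\log p-q\log q,$$
and denote by $P_k(n)$ the probability that $A_n$ has an eigenvalue of multiplicity at least $k$. Thus $P_2(n)=\Pp\{A_n\in\Delta\}$.

\subsection{Sign matrices with repeated eigenvalues}
Three equal rows force the eigenvalue $0$ to be double. Vu \cite[Sec.~8]{Vu} conjectured that this gives the true exponential rate, that is, $P_2(n)=4^{-n+o(n)}$ in the sign model.

\begin{thm}[Repeated eigenvalues of sign matrices]\label{thm:sign}
In the sign model, and for $G(n,\frac12)$, we have for every fixed $k\ge2$
$$2^{-kn-O(1)}\le P_k(n)\le 2^{-(k-1)n+o(n)}.$$
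In particular $\Pp\{A_n\in\Delta\}\le 2^{-n+o(n)}$.
\end{thm}

\begin{rem}
Babai asked whether $P_2(n)\to0$. Tao and Vu \cite{TV} proved this with the bound $n^{-C}$ for every $C$. Nguyen, Tao and Vu \cite{NTV} obtained $\exp(-n^c)$, and Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS2} obtained $e^{-cn}$. We know of no earlier bound with an explicit exponential rate.
\end{rem}

\begin{rem}
Theorem \ref{thm:sign} does not prove Vu's conjecture: it gives half of the conjectured exponent. By Theorem \ref{thm:degree} below, what remains open is the contribution of repeated eigenvalues whose degree over $\Q$ is at least of order $\sqrt{n/\log n}$.
\end{rem}

\subsection{Random graphs}
For sparser graphs the upper and lower bounds meet.

\begin{thm}[The exact rate for random graphs]\label{thm:graph}
In the graph model, if $(k-1)\sH\ge k\log(1/q)$, then $P_k(n)=q^{kn+o(n)}$. In particular, for every fixed $0<p\le0.24$,
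$$\Pp\{G(n,p)\text{ has a repeated eigenvalue}\}=(1-p)^{2n+o(n)}.$$
\end{thm}
For every $p<\frac12$ the hypothesis holds once $k$ is large. The rate is that of having $k$ isolated vertices.

\subsection{Eigenvalues of small degree}
The next theorem is sharp in both models and for all $k$. For $k=2$ it is Vu's conjecture for eigenvalues of degree $o(\sqrt{n/\log n})$.

\begin{thm}[Eigenvalues of small degree]\label{thm:degree}
Fix $k\ge1$. In both models:
\begin{enumerate}
\item uniformly in $\lambda\in\R$, the probability that $\lambda$ is an eigenvalue of multiplicity at least $k$ is at most $q^{kn+o(n)}$;
\item if $1\le d_n=o(\sqrt{n/\log n})$, the probability that $A_n$ has an eigenvalue of degree at most $d_n$ and multiplicity at least $k$ equals $q^{kn+o(n)}$.
\end{enumerate}
\end{thm}

\begin{rem}
The case $\lambda=0$, $k=1$ is the singularity problem. For independent entries the rate $2^{-n+o(n)}$ is due to Tikhomirov \cite{Tik}; see \cite{JSS,HSW} for exact asymptotics. For symmetric sign matrices the bound $e^{-cn}$ was proved in \cite{CJMS1}, and the sharp rate in the recent preprint \cite{OAI}. For rational factors of the characteristic polynomial, Xiang \cite{Xiang} excluded degrees up to $n^\eta$, $\eta<\frac1{27}$, for sign matrices with zero diagonal, with a stretched exponential failure probability. Irreducibility under the extended Riemann hypothesis is proved in \cite{FJSS}.
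\end{rem}

\subsection{Every eigenvalue determines a row}
Let $A^{(j)}$ be the matrix $A$ without its $j$-th row and column, and let $x_j$ be the $j$-th column without its diagonal entry. The three theorems above are consequences of the following one.

\begin{thm}[Structure theorem]\label{thm:list}
Let $\alpha>0$ and let $n$ be large. To every matrix $B$ of order $n$ in the model and every $\lambda\in\R$ one can attach a set $\cL(B,\lambda)\subset S^n$ of size at most $2^{\alpha n}$, so that $A=A_{n+1}$ has the following property with probability at least $1-\exp(-n^{1.01})$.

For every eigenvalue $\lambda$ of $A$ and every set of indices $J_0$ with $|J_0|\le n^{0.01}$ and $|J_0|<\deg\lambda$, there is $j\notin J_0$ such that $x_j\in\cL(A^{(j)},\lambda)$.
\end{thm}

Here is the idea of the proof. The entries of $G=(B-\lambda)^{-1}$ lie in the number field $\Q(\lambda)$, and $G$ is large at many places of this field. In Section \ref{sec:places} we choose $j$ so that, for $B=A^{(j)}$, the column $x_j$ satisfies a \emph{linear} condition at a large share of these places. The conditions vary with the column, and there are too many to impose them all. In Section \ref{sec:count} we impose a linear number of them, one at a time, each at the price of a constant factor. The product formula lets us keep them independent. If there were many possible columns, we would obtain a $B$-invariant lattice of huge index containing exponentially many points of $S^n$. In Section \ref{sec:lattice} we show that a random $B$ has no such lattice.

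\begin{rem}
The closest earlier work is \cite{OAI}, which treats $\lambda=0$. That paper also uses the denominators of $B^{-1}$ and the isotropy of the new column. From it we take the use of the reverse Minkowski theorem \cite{RS} and one result, Theorem \ref{thm:cover} below. Its counting goes through a potential function followed along chains of minors. We use a different argument, because $\lambda$ is not known in advance and may have any degree. The Fourier bound and the net argument in Section \ref{sec:lattice} follow the usual pattern of Littlewood--Offord theory. The gain from typical rows in Theorem \ref{thm:graph} is the one exploited in \cite{JSS}.
\end{rem}

\section{The probability of a multiple eigenvalue}
In this section we deduce Theorems \ref{thm:sign}--\ref{thm:degree} from Theorem \ref{thm:list}. We use two simple facts. The column $x_j$ is independent of $A^{(j)}$, and deleting a row and a column lowers a multiplicity by at most one.

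\subsection{Proof of Theorem \ref{thm:degree}}
Let $\pi_k(n)$ be the probability that a given $\lambda$ has multiplicity at least $k$. Each vector of $S^n$ has probability at most $q^n$. So Theorem \ref{thm:list} with $J_0=\emptyset$ gives
$$\pi_k(n+1)\le(n+1)\,2^{\alpha n}q^n\,\pi_{k-1}(n)+\exp(-n^{1.01}).$$
As $\alpha$ is arbitrary, (1) follows by induction on $k$.

An eigenvalue of $A_n$ is an algebraic integer with all conjugates in $[-n,n]$. There are $\exp(O(d^2\log n))$ such numbers of degree at most $d$, which gives the upper bound in (2). For the lower bound, $0$ has multiplicity at least $k$ if the first $k+1$ rows are equal (sign model) or the first $k$ rows vanish (graph model). These events have probability at least $q^{kn+O(1)}$. \qed

\subsection{Proof of Theorems \ref{thm:sign} and \ref{thm:graph}}
Call $x\in S^n$ \emph{typical} if its proportion of entries equal to $1$ is within $\alpha$ of $p$. A typical vector has probability at most $e^{-(\sH-O(\alpha))n}$. The entries of $t$ given columns outside the corresponding $t$ rows are independent. Hence, by Hoeffding's inequality, more than $n^{0.01}$ of the $x_j$ are atypical with probability at most $\exp(-n^{1.005})$.

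Suppose that $\lambda$ has multiplicity at least $k$ and degree greater than $n^{0.01}$. Apply Theorem \ref{thm:list} $k-1$ times, each time with $J_0$ the set of atypical columns of the current matrix. The matrix that is left still has the eigenvalue $\lambda$. Now fix the deleted indices, expose that matrix, choose $\lambda$ among its at most $n$ eigenvalues, and restore the columns in reverse order. Each is a typical vector from a known set of size at most $2^{\alpha n}$. So such an eigenvalue exists with probability at most $e^{-(k-1)\sH n+o(n)}$. Together with Theorem \ref{thm:degree} this gives
\begin{equation}
q^{kn+O(1)}\le P_k(n)\le\bigl(q^{kn}+e^{-(k-1)\sH n}\bigr)e^{o(n)},
\end{equation}
and both theorems follow. For $k=2$ the hypothesis of Theorem \ref{thm:graph} reads $-p\log p+(1+p)\log(1-p)\ge0$. The left side is concave, vanishes at $0$, and is positive at $0.24$. \qed

\section{The resolvent at the places of a number field}\label{sec:places}
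This section reduces Theorem \ref{thm:list} to a counting statement, Proposition \ref{prop:count}. From now on $B$ has order $n$, $n$ is large, and $r=n^{0.95}$. We write $B=\kappa B^\circ-(\kappa-1)\one\one^T$ with a $0/1$ matrix $B^\circ$, where $\kappa=2$ in the sign model and $\kappa=1$ in the graph model. Likewise $x=\kappa x^\circ-(\kappa-1)\one$.

\subsection{Places and singular values}
Call $\lambda$ \emph{admissible} for $B$ if it is not an eigenvalue of $B$ and is an algebraic integer of degree $d\le n+1$ with all conjugates in $[-n-1,n+1]$. Let $K=\Q(\lambda)$, let $\cO$ be its ring of integers, and put
$$G=(B-\lambda)^{-1},\qquad M=dn\log n .$$
The letter $\nu$ runs over the $d$ real places and the finite places of $K$. At a prime ideal $\mathfrak p$ we set $|\beta|_\nu=(\mathrm N\mathfrak p)^{-\operatorname{ord}_{\mathfrak p}\beta}$, so that the product formula holds. If $0\ne\beta\in\cO$ has all conjugates at most $\Gamma\ge1$ in absolute value, then
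\begin{equation}\label{eq:height}
\sum_\nu\log^+|\beta|_\nu^{-1}=\sum_\nu\log^+|\beta|_\nu\le d\log\Gamma .
\end{equation}
We use Euclidean norms at real places and maximum norms at finite ones. The singular values $s_1\ge s_2\ge\cdots$ of a matrix at a finite place are the absolute values of its elementary divisors; they obey the usual min--max principle. Error terms are measured by $\gamma_\nu=\log n$ for real $\nu$ and $\gamma_\nu=\log|2|_\nu^{-1}$ for finite $\nu$. Note that $\sum_\nu\gamma_\nu\le2d\log n$.

The \emph{mass} of $G$ at $\nu$ is
$$\m_\nu=\sum_i\log^+s_i(G).$$
Every exterior power of $G$ has norm at most $e^{\m_\nu}$. At a finite place $\m_\nu=-\log|\det(B-\lambda)|_\nu$.

\subsection{Regular matrices}
We call $B$ \emph{regular} if:
\begin{enumerate}
\item[(R1)] every interval of length $2n^{0.1}$ contains at most $r$ eigenvalues of $B$;
\item[(R2)] $B^\circ-\mu$ has corank at most $r-1$ for every field $F$ with $|F|\le\exp(n^{1.2})$ and every $\mu\in F$.
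\end{enumerate}

\begin{lemma}\label{lem:regular}
The matrix $B=A_n$ is regular with probability at least $1-\exp(-n^{1.05})$.
\end{lemma}
\begin{proof}
Put $\psi_t(x)=(3n^{0.1}-|x-t|)^+$. If (R1) fails, then $\tr\psi_t(B)\ge n^{1.05}$ for some integer $|t|\le2n$. For Wigner matrices with bounded entries the expected spectral distribution is within $O(n^{-1/4})$ of the semicircle law in Kolmogorov distance \cite{Bai}. Our $B$ differs from a multiple of such a matrix by a matrix of rank one and a bounded diagonal matrix. Hence $\E\tr\psi_t(B)=O(n^{0.85})$.

The function $\psi_t$ is a linear combination of three convex $1$-Lipschitz functions $\phi$. Each $\tr\phi(B)$ is a convex $\sqrt{2n}$-Lipschitz function of the independent entries. By Talagrand's inequality, as in \cite{GZ}, it deviates from its mean by $u$ with probability $O(e^{-cu^2/n})$. So (R1) fails with probability $\exp(-\Omega(n^{1.1}))$.

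A symmetric matrix of corank $\varrho$ over any field has an invertible principal submatrix of order $n-\varrho$. The complementary block is then determined by the other entries. So a given $B^\circ-\mu$ has corank $\varrho$ with probability at most $2^nq^{\binom\varrho2}$. There are at most $\exp(2n^{1.2})$ pairs $(F,\mu)$, and a union bound gives (R2).
\end{proof}

\begin{lemma}\label{lem:mass}
Let $B$ be regular and $\lambda$ admissible. For $i>r$ we have $s_i(G)\le1$ at real places and $s_i(G)\le|2|_\nu^{-1}$ at finite places. Moreover
$$0.09\,M\le\sum_\nu\m_\nu\le1.1\,M.$$
\end{lemma}
\begin{proof}
At real places the first claim is (R1). Let $\nu$ be finite, and suppose that more than $r$ singular values of $B-\lambda$ are less than $|2|_\nu$. Then $(\mathrm N\mathfrak p)^r$ is at most the norm of $\det(B-\lambda)$, which is at most $(2n+1)^{dn}$. So $\mathrm N\mathfrak p\le\exp(n^{1.2})$. After a change of rank one, more than $r-1$ singular values of $\kappa B^\circ-\lambda$ are less than $|\kappa|_\nu$. This forces $\lambda/\kappa$ to be integral at $\nu$, and contradicts (R2) over the residue field.

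By the product formula for $\det G$, we have $\sum_\nu\m_\nu=\sum_{\nu\text{ real}}\sum_i\log^+s_i(B-\lambda)$. At each real place all these singular values are at most $2n+1$, and at least $n-r$ of them exceed $n^{0.1}$.
\end{proof}

\subsection{Good columns and defective columns}
For $x\in S^n$ put $a_\nu(x)=\log^+\|Gx\|_\nu$. Given $0<c<1$, we call $x$ \emph{$c$-good} for $(B,\lambda)$ if one of the following holds:
\begin{align}
&\sum_\nu\bigl(\m_\nu-r\,a_\nu(x)\bigr)^+\ge cM;\label{eq:first}\\
&\sum_\nu\bigl(a_\nu(x)-\tfrac13\m_\nu\bigr)^+\ge cM\quad\text{and}\quad x^TGx+\lambda\in\{-1,0,1\}.\label{eq:second}
\end{align}
We speak of good vectors of the first and of the second kind. The next result is proved in Section \ref{sec:count}.

\begin{prop}\label{prop:count}
Fix $\alpha,c\in(0,1)$. With probability at least $1-2\exp(-n^{1.05})$, the matrix $B=A_n$ is regular and has at most $2^{\alpha n}$ $c$-good vectors for every admissible $\lambda$.
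\end{prop}

Sparse eigenvectors need separate treatment. For $J\subset[n]$, let $X_J$ be the real span of $\one$ and of the columns of $B^\circ$ indexed by $J$, all restricted to the coordinates outside $J$. Let $\Gamma_J$ be the lattice of integer points of $X_J$. We call $x\in S^n$ \emph{$\delta$-defective} for $B$ if, for some $J$ with $|J|\le\delta n$, the restriction $x'$ of $x^\circ$ to $J^c$ either
\begin{itemize}
\item is within distance $n^{-2}$ of $X_J$, or
\item lies in $\Gamma_J+\ell\,\Z^{J^c}$ for some prime $\ell$.
\end{itemize}

\begin{lemma}\label{lem:defect}
For every $\alpha>0$ there is $\delta>0$ such that every $B$ has at most $2^{\alpha n}$ $\delta$-defective vectors.
\end{lemma}
\begin{proof}
Fix $J$ and the entries of $x$ in $J$, and let $\varrho=\dim X_J\le\delta n+1$. A basis matrix of $X_J$ has a minor of maximal absolute value. On the corresponding $\varrho$ coordinates, the $\ell^1$-norm of any $y\in X_J$ is at least $\|y\|_\infty$. So a $0/1$ vector within $n^{-2}$ of $X_J$ is determined by these coordinates.

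Now let $x'\notin X_J$ lie in $\Gamma_J+\ell\Z^{J^c}$. Append $x'$ to $\varrho$ independent vectors among those spanning $X_J$. The resulting matrix has a nonzero minor of order $\varrho+1$, and $\ell$ divides it. Choosing the rows of this minor and the entries of $x'$ in them leaves at most $n^2$ choices for $\ell$. For each $\ell$, a $\varrho$-dimensional space over $\mathbb F_\ell$ contains at most $2^\varrho$ vectors with entries in $\{0,1\}$. The total count is $\exp(O(\delta\log(1/\delta))n)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:list}}
We may assume $\alpha<1$. Take $\delta<1$ from Lemma \ref{lem:defect} for $\alpha/2$, and put $c=\delta/400$. Let $\cL_0(B,\lambda)$ consist of the $\delta$-defective vectors, together with the $c$-good vectors if $\lambda$ is admissible and there are at most $2^{\alpha n/2}$ of them. Let $\cL(B,\lambda)$ consist of all $x$ such that, for some $I$ with $|I|\le2r$, the restriction of $x$ to $I^c$ lies in $\cL_0(B_{I^cI^c},\lambda)$. Then $|\cL(B,\lambda)|\le2^{\alpha n}$.

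With probability at least $1-\exp(-n^{1.01})$, every principal submatrix of $A$ obtained by deleting at most $2r$ indices satisfies Proposition \ref{prop:count} with $\alpha/2$. Assume this. By (R1), $\lambda$ has multiplicity at most $(n+1)^{0.95}$. Deleting an index at which some eigenvector is nonzero lowers the multiplicity by exactly one. So it suffices to prove the following:
\begin{quote}
If $\lambda$ is a simple eigenvalue of $A$, all $A^{(j)}$ are regular, $|J_0|\le2n^{0.01}$ and $|J_0|<d$, then for some $j\notin J_0$ the column $x_j$ is $\delta$-defective or $c$-good for $(A^{(j)},\lambda)$.
\end{quote}
Suppose that no such $x_j$ is defective. Let $v\in K^{n+1}$ be the eigenvector and put $\rho_\nu=\max_{j\notin J_0}|v_j|_\nu$.

\emph{Large coordinates.} Since $|J_0|<d$, the matrix $A_{J_0J_0}-\lambda$ is invertible. Solve for $v_{J_0}$ by Cramer's rule and apply \eqref{eq:height} to the determinant. This gives $\rho_\nu>0$ and
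\begin{equation}\label{eq:J0}
\sum_\nu\log\frac{\|v\|_\nu}{\rho_\nu}=O(dn^{0.01}\log n).
\end{equation}
Call $j\notin J_0$ \emph{large at $\nu$} if $|v_j|_\nu\ge e^{-5\gamma_\nu}\rho_\nu$. We claim that at every place at least $\delta n/2$ indices are large.

Otherwise let $J'$ consist of $J_0$ and the large indices, so that $|J'|\le\delta n$. Choose $j\notin J_0$ with $|v_j|_\nu=\rho_\nu$ and scale $v$ so that $v_j=1$. For $i\notin J'$ the equation $(Av)_i=\lambda v_i$ shows that $|\sum_{l\in J'}A_{il}v_l|_\nu$ is less than $|2|_\nu$ if $\nu$ is finite, and at most $3n^{-4}$ if $\nu$ is real. Put $J=J'\setminus\{j\}$. At a real place it follows that $x_j'$ is within $n^{-2}$ of $X_J$. At a finite place above $\ell$ it follows that $x_j'$ reduces into the span of $\Gamma_J$ over the residue field, hence into its span over $\mathbb F_\ell$. In both cases $x_j$ is defective, which proves the claim.

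\emph{Splitting the mass.} Write $\operatorname{adj}(A-\lambda)=\beta\,vv^T$ with $\beta\in K^\times$. At a finite place put $\ft_\nu=-\log(|\beta|_\nu\|v\|_\nu^2)\ge0$. At a real place put $\ft_\nu=\sum_\mu\log^+|\mu-\lambda|_\nu^{-1}$, where $\mu$ runs over the other $n$ eigenvalues of $A$. These numbers do not depend on $j$.

Let $v_j\ne0$ and $B=A^{(j)}$. Then $\det(B-\lambda)=\beta v_j^2$, so $\lambda$ is admissible. The vector $Gx_j$ is $-v/v_j$ with its $j$-th entry removed, and $x_j^TGx_j=A_{jj}-\lambda$. Therefore
\begin{equation}\label{eq:split}
a_\nu(x_j)=\log\frac{\|v\|_\nu}{|v_j|_\nu}+O(\gamma_\nu),\qquad \m_\nu=\ft_\nu+2a_\nu(x_j)+O(\gamma_\nu).
\end{equation}
At finite places both relations are exact. At a real place we have used
$$|\det(B-\lambda)|=\frac{v_j^2}{\|v\|^2}\prod_\mu|\mu-\lambda|,$$
and the fact that, by interlacing, the sums of $\log^+|\,\cdot-\lambda|$ over the spectra of $A$ and $B$ differ by $O(\log n)$.

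\emph{Case 1: $\sum_\nu\ft_\nu\ge M/100$.} By averaging, some $j\notin J_0$ is large at a set of places whose $\ft_\nu$ add up to at least $\delta M/300$. By \eqref{eq:J0} and \eqref{eq:split}, the $a_\nu(x_j)$ add up to $O(dn^{0.01}\log n)$ over this set. Since $r\,dn^{0.01}\log n=o(M)$, the column $x_j$ satisfies \eqref{eq:first}.

\emph{Case 2: $\sum_\nu\ft_\nu<M/100$.} Take any $j\notin J_0$ with $v_j\ne0$. By \eqref{eq:split} and Lemma \ref{lem:mass},
$$\sum_\nu\bigl(a_\nu(x_j)-\tfrac13\m_\nu\bigr)=\tfrac16\sum_\nu\m_\nu-\tfrac12\sum_\nu\ft_\nu-o(M)\ge0.009\,M.$$
So $x_j$ satisfies \eqref{eq:second}. \qed

\section{The number of good columns}\label{sec:count}
The aim of this section is Proposition \ref{prop:count}. Exponents in bounds of the form $n^{O(1)}$ depend only on $\alpha$. We put
$$\tau=\exp(-n^{0.01}),\qquad Q=\operatorname{lcm}(1,2,\dots,\lfloor n^{0.01}\rfloor),$$
so that $\log Q\le2n^{0.01}$.

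\subsection{Tests}
Let $\lambda$ be admissible for $B$. A \emph{test} is a triple $(\nu,Z,t)$. Here $Z$ is a matrix with $n$ rows, at most $n$ columns and entries in $\{0,\pm1\}$, and $t\ge0$. If $\nu$ is finite, $e^t$ is required to lie in the value group. A vector $y\in\Z^n$ \emph{passes} the test if $\|Z^TGy\|_\nu\le e^t$. The \emph{weight} of the test is
$$w=\sum_{i\le r}\bigl(\log s_i(GZ)-t\bigr)^+,$$
with singular values taken at $\nu$.

A sequence of at most $n$ tests defines a seminorm $N:\Z^n\to[0,\infty]$. We put $N(y)=\infty$ if $y$ fails one of the tests at a finite place, and otherwise
$$N(y)^2=\tau^2\sum_{\text{tests at real places}}e^{-2t}\|Z^TGy\|_\nu^2 .$$
The set $\Lambda=\{N<\infty\}$ is a subgroup of finite index, on which $N$ agrees with a Euclidean seminorm of $\R^n$. A vector that passes all the tests has $N(y)\le\sqrt n\,\tau$.

For $h\in\Z[X]$ put $h_1=(h-h(\lambda))/(X-\lambda)\in\cO[X]$. Then
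\begin{equation}\label{eq:shift}
G\,h(B)y=h(\lambda)\,Gy+h_1(B)y .
\end{equation}
The last term is integral at finite places. At real places it has norm at most $n^{O(1)}\|y\|$, if $h$ has degree $O(1)$ and coefficients $n^{O(1)}$. In particular $B\Lambda\subset\Lambda$ and
\begin{equation}\label{eq:inv}
N(By)\le n^3\bigl(N(y)+\tau\|y\|\bigr).
\end{equation}

The next result is proved in Section \ref{sec:lattice}. It says that tests passed by many points of $S^n$ are very weak, once a small polynomial in $B$ is applied.

\begin{prop}\label{prop:lattice}
For every $\alpha\in(0,1)$ there is $C$ such that, for every fixed $\eps\in(0,0.01]$, the matrix $B=A_n$ has the following property with probability at least $1-\exp(-n^{1.5})$.

Let $\lambda$ be admissible, and let $\cH$ be the set of nonzero integer polynomials of degree less than $\min(d,C)$ with coefficients at most $n^C$ in absolute value. Suppose that $2^{\alpha n}$ points of $S^n$ pass a sequence of at most $n$ tests, with seminorm $N$. Then there are $h\in\cH$, a set $D\subset[n]$ with $|D|\le\eps n$, and integer vectors
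\begin{equation}\label{eq:y}
y_j=m_je_j+\sum_{i\in D}c_{ij}e_i\quad(j\notin D),\qquad 1\le m_j\le n^\eps,\quad|c_{ij}|\le n^\eps,
\end{equation}
such that $N(h(B)y_j)\le n^4$ for all $j\notin D$.
\end{prop}

\subsection{Good columns pass heavy tests}
\begin{lemma}\label{lem:popular}
Let $B$ be regular and let $X$ be a nonempty set of $c$-good vectors, all of the same kind. One can choose a test $(\nu,Z_\nu,t_\nu)$ at every place so that each is passed by at least $\frac c6|X|$ elements of $X$, the weights add up to at least $cM/2$, and $Z_\nu=0$ for all but finitely many $\nu$.
\end{lemma}
\begin{proof}
Let $u_\nu(x)$ be the $\nu$-th term of the sum in \eqref{eq:first} or \eqref{eq:second}. Then $u_\nu(x)\le\m_\nu+\gamma_\nu$, and $u_\nu=0$ for all but finitely many $\nu$. Let $u_\nu^*$ be the largest number such that
$$X_\nu=\{x\in X:u_\nu(x)\ge u_\nu^*\}$$
has at least $\frac c3|X|$ elements. Averaging over $X$ and using Lemma \ref{lem:mass}, we get $cM\le\sum u_\nu^*+\frac c3\cdot1.2M$. So $\sum u_\nu^*\ge0.6\,cM$.

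If $u_\nu^*=0$, take $Z_\nu=0$ and $t_\nu=0$. In the other cases below we round $e^{t_\nu}$ down to the value group when $\nu$ is finite. This keeps the set of passing vectors and does not lower the weight.

For the first kind, take for $Z_\nu$ the identity matrix and $t_\nu=(\m_\nu-u_\nu^*)/r$. All of $X_\nu$ passes. By Lemma \ref{lem:mass} the weight is at least $u_\nu^*$ at a real place and at least $u_\nu^*-n\gamma_\nu$ at a finite one. The total loss is $dn\log2=o(M)$.

For the second kind, take three elements of $X_\nu$ and let $(b_{il})$ be their Gram matrix for the form $G$. Its diagonal entries are at most $e^{O(\gamma_\nu)}$ in absolute value, and all its minors are at most $e^{\m_\nu+O(\gamma_\nu)}$. The principal minors of order two give $|b_{il}|_\nu^2\le e^{\m_\nu+O(\gamma_\nu)}$. The determinant then gives
$$|b_{12}b_{13}b_{23}|_\nu\le e^{\m_\nu+O(\gamma_\nu)}.$$
So for a suitable $t_\nu=\frac13\m_\nu+O(\gamma_\nu)$, the graph that joins $x,y\in X_\nu$ when $|x^TGy|_\nu>e^{t_\nu}$ has no loops and no triangles. By Mantel's theorem some vertex $x_0$ has degree at most $|X_\nu|/2$. Take $Z_\nu=x_0$. At least half of $X_\nu$ passes, and the weight is at least $a_\nu(x_0)-t_\nu\ge u_\nu^*-O(\gamma_\nu)$.
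\end{proof}

\subsection{The product formula}
Vectors of the form \eqref{eq:y} cannot come close to passing a family of tests of large total weight.

\begin{lemma}\label{lem:product}
Let $y_j$ be as in \eqref{eq:y}, with $|D|\le\eps n$ and $\eps\le0.01$. At each place take a test $(\nu,Z_\nu,t_\nu)$ of weight $w_\nu$ and a number $u_\nu\ge0$ such that $\|Z_\nu^TGy_j\|_\nu\le e^{t_\nu+u_\nu}$ for all $j\notin D$. Then
$$\sum_\nu w_\nu\le5\eps M+r\sum_\nu u_\nu+o(M).$$
\end{lemma}
\begin{proof}
Let the columns of $V$ be a basis of the lattice of integer vectors orthogonal to all $y_j$. It has rank $|D|$. Its covolume is at most the volume spanned by the $y_j$, which is at most $n^{\eps n}n^{2|D|}\le n^{3\eps n}$. Let $\beta\in\cO$ be a nonzero maximal minor of $(B-\lambda)V$, with $\beta=1$ if $D=\emptyset$.

Fix $\nu$. Put $b_\nu=\log|Q|_\nu^{-1}$ if $\nu$ is finite and $b_\nu=\log n$ if it is real. Let $\rho=\exp(t_\nu+u_\nu+b_\nu)$ and $W=GZ_\nu$. Let $W_2$ have rows $y_j^TW/m_j$ for $j\notin D$ and zero rows in $D$. Then the columns of $W_1=W-W_2$ lie in the span of $V$.

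Since $m_j$ divides $Q$, we have $\|W_2\|_\nu\le\rho$ at a finite place. At a real place $\|W_2\|_\nu\le\rho/2$. Hence $(B-\lambda)W_1=Z_\nu-(B-\lambda)W_2$ has norm at most $\rho$ and $2n\rho$, respectively. If $s_i(W)>\rho$, then $s_i(W_1)$ is equal to $s_i(W)$ in the first case and at least $s_i(W)/2$ in the second. In that event, by the min--max principle, the $i$-th smallest singular value of $B-\lambda$ on the span of $V$ is at most
$$\frac{C_\nu\,\rho}{s_i(W)},\qquad C_\nu=1\ \text{ for finite }\nu,\quad C_\nu=4n\ \text{ for real }\nu .$$
All singular values of $B-\lambda$ are at most $C_\nu$. Therefore
$$\log|\beta|_\nu\le-w_\nu+r(u_\nu+b_\nu)+\begin{cases}0,&\nu\text{ finite},\\5\eps n\log n,&\nu\text{ real}.\end{cases}$$
Sum over $\nu$, and note that $r\sum b_\nu=O(dn^{0.96})=o(M)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:count}}
Put $s=\lfloor\sigma n\rfloor$ with $\sigma=\alpha/(2\log_2(6/c))$, and let $\eps>0$ be small in terms of $\alpha$ and $c$. Assume that $B$ is regular and satisfies Proposition \ref{prop:lattice} with $\alpha/3$ and $\eps$. Suppose that, for some admissible $\lambda$, there is a set $X_0$ of at least $2^{\alpha n-1}$ good vectors of one kind.

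\emph{Choosing the tests.} We choose $s$ tests in turn. Let $N_i$ be the seminorm of the first $i$ tests, and let $X_i$ be the set of elements of $X_0$ that pass them. We shall have $|X_i|\ge(c/6)^i|X_0|\ge2^{\alpha n/3}$.

At step $i$, apply Proposition \ref{prop:lattice} to $N_{i-1}$ to get $h$ and the $y_j$. Apply Lemma \ref{lem:popular} to $X_{i-1}$ to get a test at each place. Put
$$\omega_\nu=\max_{j\notin D}\bigl(\log\|Z_\nu^TG\,h(B)y_j\|_\nu-t_\nu\bigr)^+ .$$
We have $h(\lambda)\ne0$, because $\deg h<d$. By \eqref{eq:shift}, Lemma \ref{lem:product} applies with $u_\nu=\omega_\nu+\log^+|h(\lambda)|_\nu^{-1}+O(\gamma_\nu)$. The weights add up to at least $cM/2$, so with \eqref{eq:height} we obtain
\begin{equation}\label{eq:omega}
\sum_\nu\omega_\nu\ge dn^{0.05}.
\end{equation}
Choose $\nu$ at random, with probability proportional to $\omega_\nu$. Take $(\nu,Z_\nu,t_\nu)$ as the $i$-th test, and let $z_i$ be a vector $h(B)y_j$ attaining the maximum in $\omega_\nu$. Then
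\begin{equation}\label{eq:z}
\|z_i\|\le n^{O(1)},\qquad N_{i-1}(z_i)\le n^4 .
\end{equation}

\emph{Most steps survive every polynomial.} For $h\in\cH$ put
$$\xi_\nu(h)=\log^+|h(\lambda)|_\nu^{-1}+\begin{cases}\log|Q|_\nu^{-1},&\nu\text{ finite},\\3n^{0.01},&\nu\text{ real}.\end{cases}$$
By \eqref{eq:height}, $\sum_\nu\xi_\nu(h)\le6dn^{0.01}$. Say that a step \emph{survives} $h$ if $\omega_\nu>\xi_\nu(h)$ at the chosen place. By \eqref{eq:omega}, a step fails to survive a given $h$ with conditional probability at most $6n^{-0.04}$. So more than $s/2$ steps fail with probability at most $2^s(6n^{-0.04})^{s/2}$. Since $|\cH|\le n^{O(1)}$, we can fix an outcome in which every $h\in\cH$ is survived by at least $s/2$ steps.

\emph{The contradiction.} Apply Proposition \ref{prop:lattice} once more, to $N_s$. Let $h$, $D$ and $y_j$ be the result, and let $I$ be the set of steps that survive $h$. Consider the sums
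$$z=\sum_{i\in I}k_iz_i,\qquad k_i\in\Z,\quad1\le k_i\le n^{0.01}.$$
There are at least $n^{\sigma n/300}$ choices of coefficients.

Let $z,z'$ come from two different choices, and let $i$ be the first index with $k_i\ne k_i'$. Let $(\nu,Z,t)$ be the $i$-th test, and evaluate $e^{-t}\|Z^TGh(B)(z-z')\|_\nu$ using \eqref{eq:shift}. The main term, which comes from $z_i$, has size $|k_i-k_i'|_\nu|h(\lambda)|_\nu e^{\omega_\nu}$. This exceeds $1$ at a finite place and $\tau^{-3}$ at a real one. By \eqref{eq:z}, all other terms are at most $1$ and $n^{O(1)}/\tau$, respectively. In both cases
\begin{equation}\label{eq:far}
N_s\bigl(h(B)(z-z')\bigr)\ge\tau^{-1}.
\end{equation}

On the other hand, subtract from $z$ multiples of the $y_j$ so that its $j$-th coordinate lies in $[0,m_j)$ for every $j\notin D$. The multipliers are at most $n^{O(1)}$, and the remainder takes at most $n^{O(\eps n)}$ values. If $\eps$ is small enough, two choices of coefficients give the same remainder. For them $N_s(h(B)(z-z'))\le n^{O(1)}$, which contradicts \eqref{eq:far}. \qed

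\section{Invariant lattices with many points of the cube}\label{sec:lattice}
It remains to prove Proposition \ref{prop:lattice}. A quantity is called \emph{negligible} if it is at most $n^{O(1)}\tau$.

\subsection{Two results on lattices}
We write $\det L$ for the covolume of a lattice $L$ in its span. The height of a rational subspace $W\subset\R^n$ is $\hgt W=\det(W\cap\Z^n)$.

\begin{thm}[Reverse Minkowski theorem {\cite[Thm.~1.2]{RS}}]\label{thm:RM}
Let $L$ be a lattice of rank at most $n$, all of whose sublattices have determinant at least $1$. Put $t=10(\log n+2)$. Then $\sum_{y\in L}e^{-\pi t^2\|y\|^2}\le\frac32$.
\end{thm}

\begin{thm}[Low-height cover {\cite[Sec.~4]{OAI}}]\label{thm:cover}
For large $n$ there is a list of at most $2^{n^2/\log\log n}$ rational subspaces of $\R^n$ with the following property. For every rational subspace $W$ with $\hgt W\le\exp(n(\log\log n)^2)$, some $U$ in the list satisfies
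$$\dim U+\dim W-2\dim(U\cap W)\le n/\log\log n .$$
\end{thm}

Replace each $U$ in the list by one such $W$ close to it, and discard $U$ if there is none. This doubles the distance bound and lets us assume $\hgt U=n^{o(n)}$ throughout the list.

\begin{lemma}\label{lem:tuple}
Put $l=\lceil\alpha n/4\rceil$. There is a fixed list of $2^{o(n^2)}$ tuples $(u_1,\dots,u_l)$ of linearly independent integer vectors of norm at most $n^2$ with the following property.

Let $N$ be as in Proposition \ref{prop:lattice} and fix $\eps_1\in(0,1)$. For some tuple in the list there is $D_1\subset[l]$ with $|D_1|=o(n)$ such that, for each $i\notin D_1$, some vector
$$m_iu_i+\sum_{i'\in D_1}c_{i'i}u_{i'},\qquad1\le m_i\le n^{\eps_1},\quad|c_{i'i}|\le n^{\eps_1},$$
with integer coefficients has negligible seminorm $N$.
\end{lemma}
\begin{proof}
Give $\Lambda$ the Euclidean norm $\|y\|_*^2=\|y\|^2+(N(y)/\tau)^2$. Points of $S^n$ that pass the tests have $\|x\|_*^2\le2n$. Let $L\subset\Lambda$ be a primitive sublattice that minimizes $\det_*L/(\log n)^{2\rk L}$. Then $\det_*L\le(\log n)^{2n}$, and every sublattice $L'$ of the orthogonal quotient $\Lambda/L$ has determinant at least $(\log n)^{2\rk L'}$.

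By Theorem \ref{thm:RM}, the quotient has $\exp(O(n/\log^2n))$ points of norm at most $\sqrt{2n}$. So one coset of $L$ contains $2^{\alpha n/2}$ points of $S^n$. Hence $\rk L\ge\alpha n/2$.

The span of $L$ has height at most $\det_*L$. Let $U$ be the member of the cover close to it, and put $\varrho=\dim U$ and $L_1=L\cap U$. Then $\varrho\ge\alpha n/2-o(n)$ and $\rk L_1=\varrho-o(n)$. Projection along $U$ embeds $L/L_1$ in the projection of $\Z^n$ and does not increase norms. Every sublattice of that projection has determinant at least $1/\hgt U$. Therefore
$$\det\nolimits_*L_1\le\det\nolimits_*L\cdot\hgt U=n^{o(n)}.$$

By Blichfeldt's principle, $U$ contains at least $n^{1.5\varrho-o(n)}$ integer points of norm at most $n^2$. A subspace of dimension $\varrho'$ contains at most $(3n^2)^{\varrho'}$ of them. So we can choose $l$ independent ones $u_1,\dots,u_l$, depending only on $U$. These tuples form the list.

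In the same way, $L_1$ has at least $n^{3.5\varrho-o(n)}$ points with $\|y\|_*\le n^4$. The space $U$ has at most $n^{3.5\varrho+o(n)}$ integer points of norm at most $2n^4$, as one sees by projecting it injectively to $\varrho$ coordinates.

Let $D_1$ be a maximal set such that no nontrivial integer combination of the $u_i$, $i\in D_1$, with coefficients at most $n^{\eps_1}$ in absolute value lies in $\{y\in L_1:\|y\|_*\le2n^4\}$. The translates of $\{y\in L_1:\|y\|_*\le n^4\}$ by the combinations with coefficients in $[0,n^{\eps_1}]$ are then disjoint. Comparing the two counts gives $n^{\eps_1|D_1|}\le n^{o(n)}$. Maximality gives the required vectors, with $N\le2n^4\tau$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lattice}}
Set
$$\eta=\frac\alpha{100},\quad k_0=\Bigl\lceil\frac{100}\alpha\Bigr\rceil,\quad C=\Bigl\lceil\frac{300k_0}\alpha\Bigr\rceil,\quad R=n^C,\quad R'=n^{10k_0}R,$$
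and $k=\min(d,k_0)$. Put $c_1=\frac1{20}\eps\eta\log(1/q)$. We shall also use a constant $\eps_2$ that is small in terms of all these, and a constant $\eps_1$ that is small in terms of $\eps_2$. Let $\cH_0\subset\cH$ consist of the polynomials of degree less than $k$ with coefficients less than $R$ in absolute value. We write $\T=\R/\Z$, denote the distance to $0$ in $\T$ by $\|\cdot\|_\T$, and put $e(t)=e^{2\pi it}$.

Suppose that the conclusion fails for some $\lambda$ and $N$. We show that $B$ then lies in an event of probability $\exp(-\Omega(n^2))$ that does not depend on $\lambda$ or $N$.

For $h\in\cH_0$ let $D_h$ be a maximal set such that
\begin{equation}\label{eq:free}
N(h(B)y)>n^4\quad\text{for all }0\ne y\in\Z^{D_h}\text{ with }\|y\|_\infty\le n^\eps .
\end{equation}
Maximality gives vectors \eqref{eq:y} with $D=D_h$ and $N(h(B)y_j)\le n^4$. Hence $|D_h|>\eps n$. Since $|\cH_0|\le n^{O(1)}$, a random choice gives disjoint sets $I_1,I_2$ of size $\lfloor\eta n/2\rfloor$, each meeting every $D_h$ in at least $\eps\eta n/4$ indices. Put $I=I_1\cup I_2$.

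\medskip
\emph{Step 1: a random point of the torus.} Let $\theta'\in\T^n$ be the sum of a uniform element of the annihilator of $\Lambda$ and an independent vector $\Sigma g$. Here $g$ is a standard Gaussian vector, and $\Sigma$ is a symmetric matrix with $\|\Sigma y\|=N(y)$ on $\Lambda$. Let $\theta''$ be an independent copy and $\theta=\theta'-\theta''$. Then
\begin{equation}\label{eq:fourier}
\E\,e(\langle\theta,y\rangle)=\exp\bigl(-4\pi^2N(y)^2\bigr)\qquad(y\in\Z^n).
\end{equation}
With probability at least $\frac12$ we have $\|g\|\le n$, and then $\|\langle\theta',y\rangle\|_\T\le nN(y)$ for all $y$.

Take the tuple $(u_i)$ from Lemma \ref{lem:tuple}, and consider the numbers $\langle B^j\theta',u_i\rangle$ for $0\le j\le k$, on the event $\|g\|\le n$. Round those with $i\in D_1$ to precision $1/(n^3R')$. By \eqref{eq:inv} and Lemma \ref{lem:tuple}, each of the others then lies in one of $m_i\le n^{\eps_1}$ known arcs of length $1/R'$. So this event splits into at most $\Omega_0=n^{(k_0+2)\eps_1n}$ classes, in each of which all these numbers are known to within $1/R'$.

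Let $\mathcal E$ be the event that $\theta'$ and $\theta''$ lie in the same class. Then $\Pp(\mathcal E)\ge1/(4\Omega_0)$, and on $\mathcal E$
\begin{equation}\label{eq:tube}
\|\langle B^j\theta,u_i\rangle\|_\T\le1/R'\qquad(0\le j\le k,\ 1\le i\le l).
\end{equation}
If $d\le k_0$, let $f$ be the minimal polynomial of $\lambda$. Its coefficients are at most $(n+2)^d$. By \eqref{eq:shift} each $N(f(B)e_i)$ is negligible, so on $\mathcal E$ every coordinate of $f(B)\theta$ is negligible.

\medskip
\emph{Step 2: anticoncentration.} Let $F(t)=|R^{-1}\sum_{0\le j<R}e(jt)|^2$. Its Fourier coefficients lie in $[0,1/R]$ and are supported in $(-R,R)$. Also $0\le F\le1$, and $F(t)\ge\frac13$ for $\|t\|_\T\le1/(2R)$. Put
$$\Phi(\theta,y)=\prod_{j<k}F(\langle\theta,B^jy\rangle),\qquad\varphi(y)=\E[\Phi(\theta,y)\mid\mathcal E].$$
Let $y$ be the following random vector. Pick one of $I_1,I_2$ uniformly, and take the difference $x-x'$ of two independent vectors supported on it, with independent entries distributed as the off-diagonal entries of $B$. Call a value of $y$ \emph{bad} if $\varphi(y)\ge R^{-k(1-\eta)}$. We claim that
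\begin{equation}\label{eq:bad}
\Pp\{y\text{ is bad}\}\le e^{-c_1n}.
\end{equation}

Let $s=\lceil\eps_2n\rceil$. Given $y_1,\dots,y_{a-1}$ with $a\le s$, call $y$ \emph{dependent} on them if
$$N\Bigl(h(B)y+\sum_{b<a}h_b(B)y_b\Bigr)\le n^2\quad\text{for some }h\in\cH_0,\ h_b\in\cH_0\cup\{0\}.$$
We first show that this has probability at most $e^{-2c_1n}$.

Fix $h$, the chosen set $I_i$, the vector $x'$, and the entries of $x$ outside $D=D_h\cap I_i$. Let $\mathcal X\subset S^D$ be the set of values of the other entries for which $y$ is dependent through $h$. Put $P=\lfloor n^\eps/2\rfloor$. If $\mathcal X$ shatters a set of $\zeta$ coordinates, the sums of $P$ elements of $\mathcal X$ take at least $P^\zeta$ values.

To each such sum attach the sum of the corresponding tuples $(h_b)$, for which there are at most $(3PR)^{ks}$ possibilities. If two sums get the same tuple, their difference $w$ satisfies $N(h(B)w)\le2Pn^2\le n^4$ and $\|w\|_\infty\le n^\eps$. Then $w=0$ by \eqref{eq:free}. So $P^\zeta\le(3PR)^{ks}$, that is, $\zeta=O(\eps_2n/\eps)$. For small $\eps_2$ the Sauer--Shelah lemma gives $|\mathcal X|\le e^{c_1n}$. Hence $\mathcal X$ has probability at most $e^{c_1n}q^{|D|}\le e^{-4c_1n}$. Summing over $h$ gives the bound $e^{-2c_1n}$.

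Now suppose that \eqref{eq:bad} fails. Let $y_1,\dots,y_s$ be independent copies of $y$ conditioned to be bad. By Jensen's inequality,
$$\E\Bigl[\prod_{a\le s}\Phi(\theta,y_a)\Bigm|\mathcal E\Bigr]\ge R^{-k(1-\eta)s}.$$
Let $\mathcal A$ be the set of $a$ for which $y_a$ is not dependent on its predecessors. Expand $\prod_{a\in\mathcal A}\Phi(\theta,y_a)$ in a Fourier series. Every nonconstant term has frequency $\sum_{a\in\mathcal A}h_a(B)y_a$ with some $h_a\ne0$. Looking at the last such $a$ shows that this frequency has seminorm greater than $n^2$. By \eqref{eq:fourier}, the unconditional expectation of the product over $\theta$ is therefore at most $2R^{-k|\mathcal A|}$.

Each $a$ lies outside $\mathcal A$ with conditional probability at most $e^{-c_1n}$. Using $\Phi\le1$ for these indices, we get
$$R^{-k(1-\eta)s}\le8\Omega_0\bigl(R^{-k}+e^{-c_1n}\bigr)^s\le8\Omega_0\,2^sR^{-ks}.$$
This is false when $\eps_1$ is small, which proves \eqref{eq:bad}.

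Put $m=\lfloor c_1n/(k\log R)\rfloor$. By \eqref{eq:bad}, $\E_y\,\varphi(y)^m\le2R^{-km(1-\eta)}$. So there are values $\theta_1,\dots,\theta_m$ taken by $\theta$ on $\mathcal E$ such that
$$\E_y\prod_{a\le m}\Phi(\theta_a,y)\le2R^{-km(1-\eta)}.$$
Let $x\in S^I$ be random, with independent entries distributed as the off-diagonal entries of $B$. By the inequality of arithmetic and geometric means, $|\E\,e(\langle\omega,x\rangle)|\le\E\,e(\langle\omega,y\rangle)$ for all $\omega\in\T^n$. Bound indicator functions by $3F$ and expand in Fourier series. For any $t_{aj}\in\T$ this gives
\begin{equation}\label{eq:levy}
\Pp_x\Bigl\{\|\langle B^j\theta_a,x\rangle-t_{aj}\|_\T\le\tfrac1{2R}\ \text{ for all }a\le m,\ j<k\Bigr\}\le R^{-km(1-2\eta)}.
\end{equation}

\medskip
\emph{Step 3: the union bound.} Round $B^j\theta_a$, for $0\le j\le k$, to a nearest point $\vartheta_{aj}$ of the grid $(\frac1{R'}\Z/\Z)^n$. If $d\le k_0$, define the last one instead by $\vartheta_{ak}=-\sum_{j<k}f_j\vartheta_{aj}$, where $f_j$ are the coefficients of $f$. In both cases
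\begin{equation}\label{eq:rows}
\|(B\vartheta_{aj}-\vartheta_{a,j+1})_i\|_\T\le\tfrac1{4R}\qquad(a\le m,\ j<k,\ i\le n).
\end{equation}
Moreover, \eqref{eq:levy} remains true with $\vartheta_{aj}$ in place of $B^j\theta_a$ and radius $1/(4R)$. This is a property of the array $(\vartheta_{aj})$ and of $I$ alone.

Fix $I$ and an array with this property. Expose all of $B$ except the block $I^c\times I$ and its transpose. The rows of this block are independent copies of $x$. So \eqref{eq:rows} holds with probability at most
$$R^{-km(1-2\eta)(1-\eta)n}\le R^{-(1-3\eta)kmn}.$$

It remains to count the arrays. By \eqref{eq:tube}, the cube of side $1/R'$ around a rounded point lies in
$$\{\vartheta\in\T^n:\|\langle\vartheta,u_i\rangle\|_\T\le n^4/(2R')\text{ for all }i\le l\}.$$
This set has Haar measure $(n^4/R')^l$, because the $u_i$ are linearly independent. So for a given tuple $(u_i)$, each rounded point has at most $R'^{\,n}(n^4/R')^l\le R^{(1-\alpha/5)n}$ possible values.

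If $d>k_0$, there are $(1+1/k_0)km$ rounded points. If $d\le k_0$, there are $km$ of them, and $n^{O(1)}$ choices of $f$. Since
$$(1-\alpha/5)(1+1/k_0)\le1-3\eta-\alpha/10,$$
the total probability for given $k$, $I$ and $(u_i)$ is at most $n^{O(1)}R^{-\alpha kmn/10}=\exp(-\Omega(n^2))$. There are only $2^{o(n^2)}$ choices of $k$, $I$ and $(u_i)$. This completes the proof of Proposition \ref{prop:lattice}, and with it the proofs of Theorems \ref{thm:sign}--\ref{thm:list}. \qed

\begin{thebibliography}{99}
\bibitem{Bai} Z.~D. Bai, Convergence rate of expected spectral distributions of large random matrices. Part I. Wigner matrices, \emph{Ann. Probab.} 21 (1993), 625--648.
\bibitem{BKL} P. Breiding, K. Kozhasov and A. Lerario, On the geometry of the set of symmetric matrices with repeated eigenvalues, \emph{Arnold Math. J.} 4 (2018).
\bibitem{CJMS1} M. Campos, M. Jenssen, M. Michelen and J. Sahasrabudhe, The singularity probability of a random symmetric matrix is exponentially small, \emph{J. Amer. Math. Soc.} 38 (2025).
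\bibitem{CJMS2} M. Campos, M. Jenssen, M. Michelen and J. Sahasrabudhe, The least singular value of a random symmetric matrix, \emph{Forum Math. Pi} 12 (2024).
\bibitem{FJSS} A. Ferber, V. Jain, A. Sah and M. Sawhney, Random symmetric matrices: rank distribution and irreducibility of the characteristic polynomial, \emph{Math. Proc. Cambridge Philos. Soc.} 174 (2023).
\bibitem{GZ} A. Guionnet and O. Zeitouni, Concentration of the spectral measure for large matrices, \emph{Electron. Commun. Probab.} 5 (2000), 119--136.
\bibitem{HSW} X. Hu, Z. Song and X. Wu, Sharp singularity asymptotics for discrete random matrices, arXiv:2609.39463.
\bibitem{JSS} V. Jain, A. Sah and M. Sawhney, Singularity of discrete random matrices, \emph{Geom. Funct. Anal.} 31 (2021).
\bibitem{NTV} H. Nguyen, T. Tao and V. Vu, Random matrices: tail bounds for gaps between eigenvalues, \emph{Probab. Theory Related Fields} 167 (2017).
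\bibitem{OAI} OpenAI, The sharp exponential rate of singularity for symmetric Bernoulli matrices, preprint, 3 October 2026, github.com/openai/math, result 239.
\bibitem{RS} O. Regev and N. Stephens-Davidowitz, A reverse Minkowski theorem, \emph{Ann. of Math.} 199 (2024), 1--49.
\bibitem{TV} T. Tao and V. Vu, Random matrices have simple spectrum, \emph{Combinatorica} 37 (2017), 539--553.
\bibitem{Tik} K. Tikhomirov, Singularity of random Bernoulli matrices, \emph{Ann. of Math.} 191 (2020), 593--634.
\bibitem{Vu} V. Vu, Recent progress in combinatorial random matrix theory, \emph{Probab. Surv.} 18 (2021), 179--200.
\bibitem{Xiang} Z. Xiang, Almost all graphs are determined by their generalized spectrum, arXiv:2610.11047.
\end{thebibliography}
\end{document}
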